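\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{summary}{Summary of the results}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{vague}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dima}{dim_A}

\begin{document}

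\title{Hausdorff measure of Anosov limit sets in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Pan, and Xu have determined the Hausdorff dimension $s$ of the limit set of an irreducible Anosov subgroup of $\SL_3(\R)$. We ask whether, as in Sullivan's theorem for convex cocompact Kleinian groups, the $s$-dimensional Hausdorff measure of the limit set is positive and finite. We work under an open bunching condition which forces $s>1$ and holds for Barbot's deformations of Fuchsian groups. For an open and dense set of such representations, we prove that the Hausdorff measure is comparable to a Patterson--Sullivan measure, that the Assouad dimension is $s$, and that every line meets the limit set in dimension at most $s-1$. We also construct Barbot representations whose limit curves have zero measure. For groups with algebraic entries, the growth of the stabilizers of lines decides which case occurs, apart from one critical value.
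\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

Sullivan \cite{Sullivan} proved that the limit set of a convex cocompact Kleinian group has positive and finite Hausdorff measure in its dimension, and that this measure is a multiple of the Patterson--Sullivan measure. In higher rank, the role of these groups is played by the Anosov groups of Labourie \cite{Labourie} and Guichard and Wienhard \cite{GW}. Denote the singular values of $\gamma\in\SL_3(\R)$ by $\alpha_1(\gamma)\ge\alpha_2(\gamma)\ge\alpha_3(\gamma)$ and put
\[
 a=\log(\alpha_1/\alpha_2),\qquad b=\log(\alpha_2/\alpha_3),\qquad \ell=a+b.
\]
A finitely generated group $\Gamma<\SL_3(\R)$ is \emph{Anosov} if $a(\gamma)$ grows at least linearly in the word length of $\gamma$. All our groups are torsion-free. The \emph{limit set} $\Lambda$ is the closure of the set of attracting fixed points of $\Gamma$ in the projective plane $\PP$.

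The action on $\PP$ is not conformal, and even the dimension of $\Lambda$ is hard to find. Estimates were given by Glorieux, Monclair, and Tholozan \cite{GMT} and by Pozzetti, Sambarino, and Wienhard \cite{PSW2}; for recent progress, see Yao \cite{Yao} and Stamatiou \cite{Stamatiou}. Li, Pan, and Xu \cite{LPX} proved that $\dimh(\Lambda)$ equals the affinity exponent whenever $\Gamma$ is irreducible. In the range above one, this exponent is
\begin{equation}\label{eq:s}
 s=\inf\Bigl\{t\in\R:\sum_{\gamma\in\Gamma}e^{-a(\gamma)-(t-1)\ell(\gamma)}<\infty\Bigr\}.
\end{equation}
The basic examples are due to Barbot \cite{Barbot}. They are the small deformations of $\diag(\rho_0,1)$, where $\rho_0$ is a discrete and faithful representation of a closed surface group in $\SL_2(\R)$. The limit set of an irreducible deformation is a Jordan curve of dimension close to $3/2$.

\begin{vague}
Does Sullivan's theorem hold for these curves? In other words, is $0<\HH^s(\Lambda)<\infty$?
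\end{vague}

Analogues of Sullivan's theorem are available when the geometry is essentially conformal. This is the case for the intrinsic metrics studied by Dey and Kapovich \cite{DK} and Dey, Kim, and Oh \cite{DKO}, and for the hyperconvex groups of \cite{PSW1}, whose limit sets in $\PP$ have dimension at most one. We know of no irreducible Anosov subgroup of $\SL_3(\R)$ with $s>1$ for which the question had been decided.

For dominated planar self-affine sets of dimension at most one, B\'ar\'any, K\"aenm\"aki, and Yu \cite{BKY} discovered that positive Hausdorff measure amounts to a uniform bound on the number of construction pieces in the fibers of certain projections. B\'ar\'any \cite{Barany} showed that above dimension one the corresponding condition is boundedness of the projected densities. Such a condition concerns all fibers, so Marstrand's theorems cannot verify it. This leads to a second question.

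\begin{vague}
Does every line meet $\Lambda$ in a set of dimension at most $s-1$?
\end{vague}

\subsection{Main contributions}

We call $\Gamma$ \emph{bunched} if
\[
 s+\kappa>2,\qquad\text{where}\quad\kappa=\liminf_{\gamma\to\infty}a(\gamma)/b(\gamma).
\]
Since $a(\gamma^{-1})=b(\gamma)$, we have $\kappa\le1$, so bunching implies $s>1$. The condition is open, and $\diag(\rho_0,1)$ has $s+\kappa=5/2$. For a subgroup $H<\Gamma$, write
\[
 \beta(H)=\limsup_{n\to\infty}\tfrac1n\log\#\{\gamma\in H:\ell(\gamma)\le n\},
\]
and let $\beta_*$ be the supremum of $\beta(H)$ over the stabilizers $H$ of projective lines.

\begin{summary}
For an irreducible Anosov group with $s>1$,
\begin{enumerate}
\item $\HH^s(\Lambda)$ is finite, and if it is positive, then $\HH^s|_\Lambda$ is comparable to a Patterson--Sullivan measure,
\item $\HH^s(\Lambda)=0$ if $\beta_*>s-1$, and this happens for some of Barbot's representations.
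\end{enumerate}
Among bunched groups, both questions above have a positive answer
\begin{enumerate}
\item[(3)] for an open and dense set of representations,
\item[(4)] whenever the matrix entries are algebraic and $\beta_*<s-1$.
\end{enumerate}
\end{summary}

We record two consequences. The Assouad dimension is denoted by $\dima$.

\begin{corollary}\label{cor:barbot}
Let $\Gamma_0$ be the fundamental group of a closed orientable surface of genus at least two. The set of representations $\diag(\rho_0,1)$ has an open neighborhood $\mathcal U\subset\Hom(\Gamma_0,\SL_3(\R))$ such that, on an open and dense subset of the irreducible representations in $\mathcal U$,
\begin{equation}\label{eq:good}
 0<\HH^s(\Lambda)<\infty,\qquad\dima(\Lambda)=s,\qquad\dimh(\Lambda\cap L)\le s-1\ \text{ for all lines }L.
\end{equation}
Every such neighborhood also contains irreducible representations with $\HH^s(\Lambda)=0$.
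\end{corollary}

\begin{corollary}\label{cor:alg}
Let $\Gamma$ be an irreducible bunched Anosov group with algebraic entries. If $\beta_*<s-1$, then \eqref{eq:good} holds. If $\beta_*>s-1$, then $\HH^s(\Lambda)=0$.
\end{corollary}

From \cite{BKY} we take the idea of reading the Hausdorff measure off the fibers of projections, and of re-inserting a magnified piece into the set by an almost rank one map. The counting of construction pieces along a line, and Theorem \ref{thm:char}, are modeled on \cite{BKY} and \cite{Barany}.

The main work is to prove the bound on the fibers. Following Furstenberg \cite{Furstenberg}, we magnify a line along each of the pieces it meets and study the resulting cloud of lines. We show that the cloud has positive dimension, raise this dimension step by step, and finish with an $L^2$ estimate. This three-stage scheme comes from the work of Bourgain, Furman, Lindenstrauss, and Mozes \cite{BFLM}, Lindenstrauss, Mohammadi, and Wang \cite{LMW}, and B\'enard and He \cite{BH} on effective equidistribution. Our second stage relies on the Furstenberg set theorem of Ren and Wang \cite{RW}, which builds on Orponen and Shmerkin \cite{OS}.

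In our setting the magnification does not preserve mass, and different branches may land on the same line. The new observation is that these two difficulties cancel. The branches which land on a given line are the inverses of the branches which leave it, so the loss from collisions is at most the extremal rate of branching.

\subsection{Open problems}

Our positivity results do not reach beyond the bunched range, and they leave one critical case undecided.

\begin{question}
Does \eqref{eq:good} hold for a typical irreducible Anosov group with $1<s\le2-\kappa$?
\end{question}

\begin{question}
Is $\HH^s(\Lambda)$ positive for a bunched group with algebraic entries and $\beta_*=s-1$?
\end{question}

Section \ref{sec:prelim} sets up the tools, and Section \ref{sec:main} states the theorems and deduces the corollaries. Vanishing of the measure is treated in Section \ref{sec:zero}. Section \ref{sec:lines} studies magnified lines, Section \ref{sec:positive} proves positivity, and Section \ref{sec:typical} verifies the hypothesis for algebraic and typical representations.

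\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, $\Gamma$ is an irreducible Anosov group with $s>1$. We write $\psi=a+(s-1)\ell$. Implicit constants and $o(\cdot)$ terms may depend on $\Gamma$ and on parameters which have been fixed, but never on points, lines, or group elements. For a measure $\nu$, its total mass is $|\nu|$, and $\nu^*(r)$ is the largest measure of a closed ball of radius $r$.

\subsection{Anosov groups}

Points of $\PP$ are unit column vectors $v$, and lines are unit row vectors $f$, both up to sign. Thus $v$ lies on $f$ if $fv=0$. On both spaces we use the metric $d(v,w)=\|v\wedge w\|$, where $\wedge$ is the cross product. Inside a norm, matrices act linearly; elsewhere they act projectively. The preimage of the line $f$ under $\gamma$ is $f^\gamma=f\gamma/\|f\gamma\|$.

A singular value decomposition of $\gamma$ provides a point $u_\gamma$ and a line $\phi_\gamma$ through it with $\|\gamma^{-1}u_\gamma\|=1/\alpha_1(\gamma)$ and $\|\phi_\gamma\gamma\|=\alpha_3(\gamma)$. We often use $\alpha_1\alpha_2\alpha_3=1$ and
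\begin{equation}\label{eq:basic}
 |fu_\gamma|\alpha_1(\gamma)\le\|f\gamma\|\le|fu_\gamma|\alpha_1(\gamma)+\alpha_2(\gamma),\qquad f\gamma\wedge f'\gamma=\gamma^{-1}(f\wedge f').
\end{equation}
Fix a finite symmetric generating set, with word length $|\cdot|$. The following facts are standard; see \cite{Labourie,GW,KLP,BPS}.

\begin{lemma}\label{lem:anosov}
Let $\Gamma$ be an Anosov group, possibly reducible.
\begin{enumerate}
\item $\Gamma$ is word hyperbolic, and $a$, $b$, and $\ell$ are comparable to the word length up to additive constants.
\item There is $K\ge1$ such that $K^{-1}\le\alpha_i(gh)/(\alpha_i(g)\alpha_i(h))\le K$ for $i\in\{1,2,3\}$ whenever $|gh|=|g|+|h|$.
\item The boundary $\partial\Gamma$ is equivariantly homeomorphic to $\Lambda$. There is a continuous equivariant family of lines $\phi_x$, $x\in\Lambda$, such that $\phi_xy=0$ for $y\in\Lambda$ if and only if $y=x$. If $\gamma_k\to x$ in $\Gamma\cup\partial\Gamma$, then $u_{\gamma_k}\to x$ and $\phi_{\gamma_k}\to\phi_x$.
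\item Anosov representations form an open set, on which the constants in \textup{(1)} and \textup{(2)} are locally uniform and the maps in \textup{(3)} vary continuously.
\end{enumerate}
\end{lemma}

Cut a geodesic into blocks of a fixed large length and use (2) and (4). This shows that a small perturbation of the representation changes $a(\gamma)$ and $b(\gamma)$ by at most $\eps|\gamma|$. Hence $s$, $\kappa$, and $\beta(H)$ for fixed $H$ are continuous functions of the representation.

Let $D\ge1$ exceed the value of $\ell$ on each generator, let $D'=D+2\log K$, and put $\Gamma_n=\{\gamma:n\le\ell(\gamma)<n+D\}$ for real $n\ge0$. Both $a$ and $\ell$ change by less than $D$ along an edge of the Cayley graph. In particular, every geodesic ray from the identity meets $\Gamma_n$.

\subsection{Ellipses}

The construction pieces of $\Lambda$ and their duals are
\[
 E_R(\gamma)=\{v:\|\gamma^{-1}v\|\le R/\alpha_1(\gamma)\},\qquad E^*_R(\gamma)=\{\phi:\|\phi\gamma\|\le R\alpha_3(\gamma)\},
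\]
where $R\ge1$. Every $v\in E_R(\gamma)$ satisfies
\begin{equation}\label{eq:shape}
 d(v,u_\gamma)\le Re^{-a(\gamma)}\quad\text{and}\quad|\phi_\gamma v|\le Re^{-\ell(\gamma)},
\end{equation}
and the $R'e^{-\ell(\gamma)}$-neighborhood of $E_R(\gamma)$ lies in $E_{R+2R'}(\gamma)$. Since $|\phi_{\gamma^{-1}}v|\le\|\gamma v\|/\alpha_1(\gamma)$,
\begin{equation}\label{eq:repel}
 |\phi_{\gamma^{-1}}v|\ge1/R\quad\text{implies}\quad\gamma v\in E_R(\gamma).
\end{equation}
If $|gh|=|g|+|h|$, then Lemma \ref{lem:anosov}(2) gives $E_R(gh)\subset E_{KR}(g)$ and $E^*_R(gh)\subset E^*_{KR}(g)$. Passing to a limit, we get $x\in E_K(g)$ and $\phi_x\in E_K^*(g)$ for all vertices $g$ of a geodesic ray from the identity to $x\in\Lambda$.

\begin{lemma}\label{lem:overlap}
If $E_R(\gamma)\cap E_R(\gamma')\ne\emptyset$, and either $|\ell(\gamma)-\ell(\gamma')|\le R$ or $|a(\gamma)-a(\gamma')|\le R$, then $|\gamma^{-1}\gamma'|$ is bounded in terms of $R$.
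\end{lemma}

\begin{proof}
By hyperbolicity, some $g$ is within bounded distance of all sides of a geodesic triangle spanned by the identity, $\gamma$, and $\gamma'$. Write $\gamma=gh$ and $\gamma'=gh'$. Lemma \ref{lem:anosov}(2) holds, with a larger constant, for the products $gh$, $gh'$, and $h^{-1}h'$. If $v$ is in both ellipses, then $\|g^{-1}v\|\ge1/\alpha_1(g)$ shows that the point $g^{-1}v$ belongs to $E_{O(1)}(h)\cap E_{O(1)}(h')$. By \eqref{eq:shape},
\[
 \|h^{-1}h'\|\le\alpha_1(h')\|h^{-1}u_{h'}\|+\alpha_2(h')\|h^{-1}\|\lesssim\|h^{-1}\|\|h'\|\bigl(e^{-\ell(h)}+e^{-a(h')}\bigr).
\]
The left-hand side is comparable to $\|h^{-1}\|\|h'\|$, so one of $h,h'$ has bounded length. Their values of $\ell$, or of $a$, differ by $O(1)$. Hence so has the other.
\end{proof}

Comparing $\gamma$ with a vertex of a ray to $x$, we conclude that
\begin{equation}\label{eq:dual}
 x\in\Lambda\cap E_R(\gamma)\quad\text{implies}\quad\phi_x\in E^*_{O(1)}(\gamma).
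\end{equation}

The series $\sum_\gamma e^{-t\psi(\gamma)}$ has critical exponent one. Hence there is a \emph{Patterson--Sullivan measure} \cite{Quint,CZZ}, that is, a probability measure $\mu$ on $\Lambda$ with
\begin{equation}\label{eq:ps}
 \mu(\gamma A)=\int_A\|\gamma y\|^{-1-s}\|\phi_y\gamma^{-1}\|^{2-s}\dd\mu(y)
\end{equation}
for all Borel sets $A\subset\Lambda$ and $\gamma\in\Gamma$. As $e^{-\psi}=\alpha_1^{-1-s}\alpha_3^{s-2}$, \eqref{eq:dual} yields
\begin{equation}\label{eq:scale}
 \mu(A)\asymp e^{-\psi(\gamma)}\mu(\gamma^{-1}A)\quad\text{for }A\subset\Lambda\cap E_R(\gamma).
\end{equation}
By irreducibility, no line carries $\mu$. Compactness and \eqref{eq:repel} then give $R_0\ge K$ such that, for each $R\ge R_0$,
\begin{equation}\label{eq:shadow}
 \mu(E_R(\gamma))\asymp e^{-\psi(\gamma)}\quad\text{and}\quad\sum_{\gamma\in\Gamma_n}e^{-a(\gamma)}\asymp e^{(s-1)n}.
\end{equation}
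The second estimate holds because the ellipses of level $n$ cover $\Lambda$ with bounded overlap.

\subsection{Slices}

A geodesic segment in the Cayley graph is \emph{$C$-admissible} for a line $f$ if
\[
 \|fg'\|\le C\alpha_2(g^{-1}g')\|fg\|
\]
for all ordered pairs $g,g'$ of its vertices. Let $\cS^C(f)$ be the set of endpoints of such segments issuing from the identity, and let $\cS^C_n(f)=\cS^C(f)\cap\Gamma_n$. We drop $C$ from the notation when it is fixed. Since $\alpha_2(\gamma^{-1})=1/\alpha_2(\gamma)$, each $\gamma\in\cS(f)$ has $\|f\gamma\|\asymp\alpha_2(\gamma)$.

Given $\gamma\in\cS_n(f)$ and $0\le m\le n$, fix an admissible segment to $\gamma$ and cut it at its first vertex $g\in\Gamma_{n-m}$. This gives the \emph{splitting}
\begin{equation}\label{eq:split}
 \gamma=gh,\qquad g\in\cS_{n-m}(f),\qquad h\in\cS(f^g),\qquad h^{-1}\in\cS(f^\gamma),\qquad|\ell(h)-m|\le D',
\end{equation}
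with the same $C$ throughout. The next lemma says that $\cS(f)$ indexes the ellipses which $f$ crosses transversally.

\begin{lemma}\label{lem:slice}
Fix $C,R\ge1$ and put $C_0=2K+2$.
\begin{enumerate}
\item There is $C'$ such that $\gamma\in\cS^{C'}(f)$ whenever there are $v\in E_R(\gamma)$ and $\phi\in E^*_R(\gamma)$ with $|fv|\le Re^{-a(\gamma)}$ and $d(f,\phi)\ge1/R$.
\item If $\gamma\in\cS^C(f)$, then $|fv|\lesssim e^{-a(\gamma)}$ on $E_R(\gamma)$. If moreover $|\gamma|$ is large, then $d(f,\phi_\gamma)\gtrsim1$, the intersection point of $f$ and $\phi_\gamma$ lies in $E_{O(1)}(\gamma)$, and $\gamma\in\cS^{4C}(f')$ whenever $d(f,f')\le e^{-2\ell(\gamma)}$.
\item There is $k$ such that deleting $k$ edges from both ends of a $C$-admissible segment leaves a $C_0$-admissible one.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g$ be a vertex of a geodesic to $\gamma$. Then $v\in E_{KR}(g)$, so $|fu_g|\lesssim e^{-a(g)}$, and \eqref{eq:basic} gives $\|fg\|\lesssim\alpha_2(g)$. Also $\phi\in E^*_{KR}(g)$ and
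\[
 \|fg\|\|\phi g\|\ge\|g^{-1}(f\wedge\phi)\|\ge1/(R\alpha_1(g)),
\]
so $\|fg\|\gtrsim\alpha_2(g)$. Now apply Lemma \ref{lem:anosov}(2).

(2) The first claim follows from $|fv|\le\|f\gamma\|\|\gamma^{-1}v\|$. Choose $k$ so that $e^{b(g)}\ge2CK$ whenever $|g|=k$. The vertex $g$ of length $k$ on the admissible segment satisfies
\[
 \alpha_2(g)/C\le\|fg\|\le K\alpha_3(g)+2d(f,\phi_\gamma)\alpha_1(g),
\]
whence $d(f,\phi_\gamma)\gtrsim1$. The intersection point is the direction of $f\wedge\phi_\gamma$, and $\|\gamma^{-1}(f\wedge\phi_\gamma)\|\le\|f\gamma\|\|\phi_\gamma\gamma\|\le C/\alpha_1(\gamma)$. Finally, with a suitable sign of $f'$, we have $\|(f-f')g\|\le2e^{-2\ell(\gamma)}\alpha_1(g)\le\frac12\|fg\|$ at all vertices $g$ once $|\gamma|$ is large.

(3) Let $g$ and $gh$ be two remaining vertices, and let $ghh'$ be the original endpoint beyond $gh$, so that $|h'|\ge k$. For large $k$, \eqref{eq:basic} gives $|f^gu_{hh'}|\le Ce^{-a(hh')}\le e^{-a(h)}$. As $u_{hh'}\in E_K(h)$, we get $|f^gu_h|\le(2K+1)e^{-a(h)}$, and therefore $\|f^gh\|\le C_0\alpha_2(h)$.
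\end{proof}

For $C\ge C_0$, define the \emph{slice exponent} and the \emph{overlap exponent} by
\begin{align*}
 \sigma&=\limsup_{n\to\infty}\tfrac1n\log\sup_f\#\{\gamma\in\cS^C(f):\ell(\gamma)\le n\},\\
 \omega&=\inf_{M\ge1}\limsup_{n\to\infty}\tfrac1n\log\sup_{f,f'}\#\{\gamma\in\cS^C(f):\ell(\gamma)\le n\text{ and }d(f^\gamma,f')\le e^{-Mn}\}.
\end{align*}
By Lemma \ref{lem:slice}(3), neither depends on $C$. Clearly $0\le\omega\le\sigma$. The inequality $\omega<s-1$ will play the role that projective separation plays in \cite{BKY}.

\begin{lemma}\label{lem:count}
Fix $C,R\ge1$ and $\eps>0$. If $0\le j\le n$ and $B\subset\PP$ is a ball of radius $e^{-j}$, then
\begin{equation}\label{eq:local}
 \#\{\gamma\in\cS^C(f):|\ell(\gamma)-n|\le R\text{ and }E_R(\gamma)\cap B\ne\emptyset\}\lesssim e^{(\sigma+\eps)(n-j)}.
\end{equation}
Furthermore, $s-1\le\sigma\le1$ and $\beta_*\le\omega$.
\end{lemma}

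\begin{proof}
Split $\gamma=gh$ with $\ell(g)=j+O(1)$. The center of $B$ lies in $E_{O(1)}(g)$, so Lemma \ref{lem:overlap} leaves $O(1)$ choices for $g$. Counting the elements $h\in\cS^C(f^g)$ gives \eqref{eq:local}.

By Lemma \ref{lem:slice}(2), the ellipses $E_{O(1)}(\gamma)$ with $\gamma\in\cS_n(f)$ meet the line $f$. Covering it by $O(e^n)$ balls of radius $e^{-n}$, we get $\sigma\le1$ from \eqref{eq:local}. By Lemma \ref{lem:slice}(1), applied with $u_\gamma$ and $\phi_\gamma$, each $\gamma$ belongs to $\cS^{C'}(f)$ for a set of lines $f$ of area $\gtrsim e^{-a(\gamma)}$. Averaging over $f$ and using \eqref{eq:shadow} gives $\sigma\ge s-1$.

Let $H$ be the stabilizer of a line $f$. If $f=\phi_x$ for some $x$, then $H$ fixes a point of $\partial\Gamma$, so it is cyclic and $\beta(H)=0$. Otherwise there is $c>0$ such that $d(f,\phi_\gamma)\ge c$ and $d(f,\phi_{\gamma^{-1}})\ge c$ for all but finitely many $\gamma$. For such $\gamma\in H$, choose $v$ on $f$ with $|\phi_{\gamma^{-1}}v|\ge c$. By \eqref{eq:repel}, the point $\gamma v$ of $f$ lies in $E_{1/c}(\gamma)$. Thus $\gamma\in\cS^{C'}(f)$ by Lemma \ref{lem:slice}(1). As $f^\gamma=f$, we get $\beta(H)\le\omega$.
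\end{proof}

\subsection{Incidence estimates}

A \emph{$(\delta,t,A)$-set} is a non-empty finite $\delta$-separated set $P$ with at most $Ar^t\#P$ points in any ball of radius $r\ge\delta$. A bounded planar set which carries a measure $\lambda$ with $\lambda^*(r)\le Ar^t|\lambda|$ for $r\ge\delta$ contains a $(\delta,t,O(A))$-set; this is the discrete Frostman lemma of \cite{FO}. We use the discretized Furstenberg set theorem of Ren and Wang \cite[Theorem 4.1]{RW} in the following form.

\begin{theorem}\label{thm:RW}
Let $0<\sigma\le1$, $0<t\le2$, and $u<\min\{t,(t+\sigma)/2,1\}$. There is $\eps>0$ such that the following holds for small $\delta$. If $P\subset B(0,2)\subset\R^2$ is a $(\delta,t,\delta^{-\eps})$-set and each $p\in P$ is assigned a $(\delta,\sigma,\delta^{-\eps})$-set of lines through $p$, then the collection of all these lines has $\delta$-covering number at least $\delta^{-\sigma-u}$.
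\end{theorem}

We need a version for projections of measures whose total mass may be small.

\begin{lemma}\label{lem:proj}
Let $0<\sigma\le1$, $0<t\le2-\sigma$, and $0<u<t/(2-\sigma)$. There is $\eps>0$ such that the following holds for small $\delta$. Let $\lambda$ be a measure on the unit disc and $(e_i)_{i\in I}$ a family of unit vectors. Suppose that, for $\delta\le r\le1$, we have $\lambda^*(r)\le\delta^{-\eps}r^t$ and every arc of length $r$ contains at most $\delta^{-\eps}(r/\delta)^\sigma$ members of the family. Call $(p,i)$ \emph{heavy} if $\lambda(\{q:|\langle q-p,e_i\rangle|\le\delta\})\ge\delta^u$. Then
\[
 \sum_{i\in I}\lambda(\{p:(p,i)\text{ is heavy}\})\le\delta^{\eps-\sigma}|\lambda|.
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails. If $|\lambda|<1$, replace $\lambda$ by the sum of $\lceil1/|\lambda|\rceil$ translates of it, by independent uniform vectors in the unit disc. The inequality still fails, since heavy pairs of a translate are heavy for the sum. For a dyadic square of side $r\ge\delta$, the masses given to it by the translates, divided by $\delta^{-\eps}r^t$, are independent variables in $[0,1]$ with total expectation $O(1)$. Their sum has a bounded exponential moment, so it exceeds $3\log(1/\delta)$ with probability $O(\delta^3)$. There are $O(\delta^{-2})$ squares. We may thus assume that $\lambda$ lives on $B(0,2)$, that $1\le|\lambda|\lesssim\delta^{-\eps}$, and that $\lambda^*(r)\le\delta^{-2\eps}r^t$ for $r\ge\delta$.

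As $\#I\lesssim\delta^{-\eps-\sigma}$, the points $p$ having at least $\frac12\delta^{\eps-\sigma}$ heavy indices have measure $\gtrsim\delta^{2\eps}$. They contain a $(\delta,t,\delta^{-5\eps})$-set. For each of its points $p$, the lines $p+e_i^\perp$ with $(p,i)$ heavy contain a $(\delta,\sigma,\delta^{-5\eps})$-set. For fixed $i$, the heavy lines have $\delta$-covering number $\lesssim|\lambda|\delta^{-u}$, so the total covering number is $\lesssim\delta^{-\sigma-u-2\eps}$. Since $t/(2-\sigma)\le\min\{t,(t+\sigma)/2,1\}$, this contradicts Theorem \ref{thm:RW} when $\eps$ is small.
\end{proof}

Fix a smooth even function $\Phi$ with $1_{[-1,1]}\le\Phi\le1_{[-2,2]}$. Put $\Phi_r(y)=r^{-1}\Phi(y/r)$ and $\Psi_r=\Phi_r-\Phi_{2r}$. The next lemma is a version of the high--low estimate of \cite{GSW,FuRen}.

\begin{lemma}\label{lem:L2}
If $\nu$ is a finite measure on points, $\lambda$ is a finite measure on lines, and $0<r\le1/100$, then
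\[
 \int\biggl|\int\Psi_r(fv)\dd\nu(v)\biggr|\dd\lambda(f)\lesssim\bigl(r^{-3}|\nu|\nu^*(r)|\lambda|\lambda^*(r)\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be an even function supported in $[-4r,4r]$ with $|\Theta|\lesssim1/r$ and $\int\Theta=0$. Suppose $d=d(v,w)\ge100r$. The image of spherical area under $f\mapsto(y,z)=(fv,fw)$ has density
\[
 2\bigl(d^2-y^2-z^2+2\langle v,w\rangle yz\bigr)^{-1/2}=2/d+O(r^2/d^3)
\]
for $|y|,|z|\le4r$. Hence $|\int\Theta(fv)\Theta(fw)\dd f|\lesssim r^2/(r+d)^3$, and this bound is trivial when $d<100r$. Since $\nu^*(2^jr)\lesssim4^j\nu^*(r)$, we obtain
\[
 \int\biggl|\int\Theta(fv)\dd\nu(v)\biggr|^2\dd f\lesssim r^{-1}|\nu|\nu^*(r).
\]
Let $F(f)=\int\Psi_r(fv)\dd\nu(v)$ and let $\Delta$ be the spherical Laplacian. The last bound applies to $F$, and also to $r^2\Delta F$, which corresponds to $\Theta(y)=r^2((1-y^2)\Psi_r'(y))'$. Integrate the interior estimate $|F(f)|^2\lesssim r^{-2}\int_{B(f,r)}(|F|^2+r^4|\Delta F|^2)$ against $\lambda$ and use the Cauchy--Schwarz inequality.
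\end{proof}

\section{Main results}\label{sec:main}

We begin with a characterization which needs no bunching. Its proof is in Section \ref{sec:zero}.

\begin{theorem}\label{thm:char}
If $\Gamma$ is an irreducible Anosov group with $s>1$, then $\HH^s|_\Lambda\lesssim\mu$ and the following conditions are equivalent:
\begin{enumerate}
\item $\HH^s(\Lambda)>0$,
\item $\mu^*(r)\lesssim r^s$ for $r>0$,
\item $\HH^s|_\Lambda\asymp\mu$.
\end{enumerate}
They imply $\sigma=s-1$. In particular, $\HH^s(\Lambda)=0$ if $\omega>s-1$.
\end{theorem}

The next two theorems are the core of the paper. They are proved in Sections \ref{sec:lines} and \ref{sec:positive}.

\begin{theorem}\label{thm:sigma}
If $\Gamma$ is an irreducible bunched Anosov group, then $\sigma=\max\{s-1,\omega\}$. Moreover, $\dima(\Lambda)\le1+\sigma$ and $\dimh(\Lambda\cap L)\le\sigma$ for every line $L$.
\end{theorem}

\begin{theorem}\label{thm:positive}
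If $\Gamma$ is an irreducible bunched Anosov group with $\omega<s-1$, then $\HH^s|_\Lambda\asymp\mu$. In particular, $0<\HH^s(\Lambda)<\infty$.
\end{theorem}

It remains to understand $\omega$. This is done in Section \ref{sec:typical}, where we prove the following two results.

\begin{theorem}\label{thm:alg}
If $\Gamma$ is an irreducible Anosov group with $s>1$ and algebraic entries, then $\omega=\beta_*$.
\end{theorem}

\begin{theorem}\label{thm:typical}
Let $\Gamma_0$ be a non-abelian free group of finite rank or the fundamental group of a closed orientable surface of genus at least two. The irreducible bunched Anosov representations form an open set $\mathcal B\subset\Hom(\Gamma_0,\SL_3(\R))$, and $\omega<s-1$ on an open and dense subset of $\mathcal B$.
\end{theorem}

Some exceptional representations do exist.

\begin{example}\label{ex:zero}
Cut a closed surface along an essential separating simple closed curve $c$, so that $\Gamma_0=H_1*_{\langle c\rangle}H_2$ with $H_1,H_2$ free of rank at least two. For $\diag(\rho_0,1)$, the function $\ell$ is the hyperbolic displacement and $a=b=\ell/2$. Hence $s=3/2$, $\kappa=1$, and $\beta(H_1)$ is the usual critical exponent of $\rho_0(H_1)$. This exponent tends to one as $c$ is pinched, so we may fix $\rho_0$ with $\beta(H_1)>1/2$.

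Choose cocycles $w_1\colon H_1\to\R^2$ for $\rho_0$ and $w_2\colon H_2\to\R^2$ for the inverse transpose $\rho_0^{-\top}$ which are not coboundaries. This is possible because cocycles form a space of dimension at least four and coboundaries one of dimension two. As $\rho_0(c)$ is hyperbolic, adding coboundaries makes $w_1(c)=w_2(c)=0$. Thus
\[
 \rho_t|_{H_1}=\begin{pmatrix}\rho_0&tw_1\\0&1\end{pmatrix},\qquad\rho_t|_{H_2}=\begin{pmatrix}\rho_0^{-\top}&tw_2\\0&1\end{pmatrix}^{-\top}
\]
define a representation of $\Gamma_0$ for each $t\ne0$. The only non-trivial proper subspace preserved by $H_1$ is $\R^2\times\{0\}$, and the only one preserved by $H_2$ is $\{0\}\times\R$. So $\rho_t$ is irreducible and $H_1$ stabilizes a projective line. For small $t$, continuity shows that $\rho_t$ is bunched and Anosov with $\omega\ge\beta(H_1)>s-1$. By Theorem \ref{thm:char}, $\HH^s(\Lambda)=0$.
\end{example}

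We can now deduce the statements of the introduction.

\begin{proof}[Proof of Corollary \ref{cor:barbot}]
Let $\mathcal U$ be the open set of bunched Anosov representations. By Theorem \ref{thm:typical}, we have $\omega<s-1$ on an open and dense subset of its irreducible part. There Theorems \ref{thm:sigma} and \ref{thm:positive}, together with $\dimh(\Lambda)\le\dima(\Lambda)$, give \eqref{eq:good}. The last claim follows from Example \ref{ex:zero}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
Theorem \ref{thm:alg} allows us to replace $\omega$ by $\beta_*$ in Theorems \ref{thm:char}--\ref{thm:positive}.
\end{proof}

\section{Hausdorff measure of limit sets having large slices}\label{sec:zero}

This section contains the proof of Theorem \ref{thm:char}. A ball with too much mass can be re-inserted into every ellipse, and its copies give a cheap cover of almost all of $\Lambda$. We then show that if there are no such balls, then the slices cannot grow faster than expected.

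\begin{proof}[Proof of Theorem \ref{thm:char}]
By \eqref{eq:shape}, $E_{R_0}(\gamma)$ is covered by $O(e^{b(\gamma)})$ sets of diameter $e^{-\ell(\gamma)}$. The cost of this cover is $e^{b(\gamma)-s\ell(\gamma)}=e^{-\psi(\gamma)}\asymp\mu(E_{R_0}(\gamma))$. Cover a compact set $A\subset\Lambda$ by the ellipses of level $n$ which meet it, use Lemma \ref{lem:overlap}, and let $n\to\infty$. We get $\HH^s(A)\lesssim\mu(A)$. This extends to open sets and then, by outer regularity, to all Borel sets. Now (2) $\Rightarrow$ (3) is the mass distribution principle, and (3) $\Rightarrow$ (1) is trivial.

Let us prove (1) $\Rightarrow$ (2). By irreducibility and compactness, there are a finite set $F\subset\Gamma$ and $R\ge R_0$ such that, for every point $v$ and line $f$, some $g\in F$ moves $v$ to distance at least $2/R$ from $f$. Let $B$ be a closed ball of small radius $r$ with $\mu(B)>0$. By \eqref{eq:repel}, for each $\gamma$ there is $g\in F$ such that $B_\gamma=\gamma gB\subset E_R(\gamma)$, and \eqref{eq:scale} gives $\mu(B_\gamma)\gtrsim e^{-\psi(\gamma)}\mu(B)$.

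In the affine charts given by its singular value decomposition, $\gamma$ acts as $\diag(e^{-a(\gamma)},e^{-\ell(\gamma)})$, and $gB$ stays in a bounded part of the chart. Hence $B_\gamma$ is covered by $O(e^{b(\gamma)})$ sets of diameter $re^{-\ell(\gamma)}$. Given $\eps>0$, we thus have
\begin{equation}\label{eq:cheap}
 \HH^s_\eps(B_\gamma)\lesssim r^se^{-\psi(\gamma)}\lesssim\frac{r^s}{\mu(B)}\,\mu(B_\gamma)
\end{equation}
whenever $|\gamma|$ is large.

Let $U\subset\Lambda$ be relatively open. For large $n$, those sets $\Lambda\cap E_R(\gamma)$ with $\gamma\in\Gamma_n$ which lie in $U$ cover half of its measure. Each meets boundedly many others, so a disjoint subfamily has measure $\gtrsim\mu(U)$. Removing the corresponding compact sets $B_\gamma$ takes away measure $\gtrsim\mu(B)\mu(U)$ and leaves an open set. Start from $U=\Lambda$ and iterate. We obtain disjoint sets $\Lambda\cap B_\gamma$ which satisfy \eqref{eq:cheap} and cover $\mu$-almost all of $\Lambda$. The remainder is $\HH^s$-null by the first paragraph. Therefore $\HH^s(\Lambda)\lesssim r^s/\mu(B)$, with a constant independent of $B$, and (1) implies (2).

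Finally, assume (2). Choose $c_0>0$ such that $b(g)\ge2c_0n$ on $\Gamma_n$ for large $n$, and let $m=c_0n$. Fix $g\in\cS_n(f)$ and an integer $j$. Consider the splittings $gh\in\cS_{n+m}(f)$ with $j\le a(h)<j+1$; if there are any, then $j\le b(g)$. By \eqref{eq:shape} and Lemma \ref{lem:slice}(2), the sets $E_{R_0}(gh)$ lie in
\[
 \{v:|\phi_gv|\lesssim e^{-n}\text{ and }|fv|\lesssim e^{-a(g)-j}\},
\]
where $d(f,\phi_g)\gtrsim1$. This set is covered by $O(e^{b(g)-j})$ balls of radius $e^{-n}$, so its measure is $\lesssim e^{-\psi(g)-j}$. The sets $E_{R_0}(gh)$ have bounded overlap and measure $\asymp e^{-\psi(g)-j-(s-1)m}$. Hence there are $O(e^{(s-1)m})$ of them. Summing over $g$ and $j$, we get
\[
 \#\cS_{n+m}(f)\lesssim me^{(s-1)m}\#\cS_n(f).
\]
Iteration gives $\#\cS_n(f)\le e^{(s-1)n+O(\log^2n)}$, and so $\sigma=s-1$.
\end{proof}

\section{Distribution of magnified lines}\label{sec:lines}

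Here we prove Theorem \ref{thm:sigma}. Lemma \ref{lem:initial} shows that the lines $f^\gamma$, $\gamma\in\cS_n(f)$, are not concentrated, and Lemma \ref{lem:increment} raises their dimension beyond $2-\sigma$. Proposition \ref{prop:light} shows that such a rich family of lines cannot favor a small collection of ellipses.

Fix $C\ge C_0$. We say that \emph{property $P(t)$ holds} if there is $0<\eta\le1$ such that for every $\eps>0$ there is $c>0$ with the following property. For all large $n$ and all lines $f$, some $G\subset\cS_n(f)$ satisfies
\begin{equation}\label{eq:P}
 \#(\cS_n(f)\setminus G)\le e^{(\sigma-c)n}\quad\text{and}\quad\#\{\gamma\in G:f^\gamma\in B\}\le e^{(\sigma+\eps)n}r^t
\end{equation}
for all balls $B$ of radius $e^{-\eta n}\le r\le1$. The \emph{measure associated to $G$} gives mass $e^{-\sigma n}$ to each $f^\gamma$, $\gamma\in G$, counted with multiplicity. Its total mass is at most $e^{o(n)}$.

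\begin{lemma}\label{lem:initial}
If $\omega<\sigma$, then $P(t)$ holds for some $t>0$.
\end{lemma}

\begin{proof}
Fix $\omega<\omega'<\sigma$. There is $M\ge1$ such that, for all $m\ge0$ and all lines $f'$, a ball of radius $r=e^{-Mm}$ contains $(f')^h$ for at most $O(e^{\omega'm})$ elements $h\in\cS(f')$ with $\ell(h)\le m+D'$. If $m\le n$, then by \eqref{eq:split} such a ball contains $f^\gamma$ for at most
\[
 e^{\sigma(n-m)+o(n)}e^{\omega'm}=e^{\sigma n+o(n)}r^{(\sigma-\omega')/M}
\]
elements $\gamma\in\cS_n(f)$. So we can take $G=\cS_n(f)$ and $\eta=1$.
\end{proof}

Write $\theta=\limsup_{\gamma\to\infty}b(\gamma)/\ell(\gamma)=1/(1+\kappa)$. Bunching means that $\theta<1/(3-s)$. As $\sigma\ge s-1$, we may then fix $\theta'$ with $\theta<\theta'<1/(2-\sigma)$.

\begin{lemma}\label{lem:increment}
If $\Gamma$ is bunched and $P(t)$ holds with $0<t\le2-\sigma$, then $P(t')$ holds with $t'=t+(\theta'-\theta)t/10$.
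\end{lemma}

\begin{proof}
Let $\eta$ be as in $P(t)$, and let $\eps$ be given by Lemma \ref{lem:proj} for $u=\theta't$. Fix $0<\eta_1\le\eta/20$ and put $m=\eta_1n$ and $r=e^{-10m}$. We claim that, after discarding $e^{(\sigma-c)n}$ elements of $\cS_n(f)$ for some $c=c(\eta_1)>0$, each ball of radius $r$ contains $f^\gamma$ for at most $e^{\sigma n+o(n)}r^{t'}$ elements $\gamma$. This suffices. Indeed, apply the claim with $\eta_1=i\eta/(20I)$ for $i\in\{1,\dots,I\}$ and discard all the exceptional sets. Rounding a radius $r\ge e^{-\eta n/2}$ up to one of these scales, or to $1$, costs a factor $e^{t'\eta n/(2I)}$, and $I$ is arbitrary.

Apply $P(t)$ at level $n-m$ to obtain $G\subset\cS_{n-m}(f)$ whose associated measure $\lambda$ satisfies
\begin{equation}\label{eq:frost}
 \lambda^*(r')\le e^{\eps m/2}(r')^t\quad\text{for }e^{-11m}\le r'\le1.
\end{equation}
Split each $\gamma\in\cS_n(f)$ as $\gamma=gh$ according to \eqref{eq:split}, and discard it if $g\notin G$. This discards an admissible number of elements, because each $g$ has at most $e^{\sigma m+o(m)}$ continuations.

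\emph{Step 1: the preimage of a ball.} Suppose that $gh$ and $g'h$ are splittings with $d(f^{gh},f^{g'h})\le2r$, and write $w=f^g\wedge f^{g'}$. By \eqref{eq:basic},
\[
 \|h^{-1}w\|=\|f^gh\|\,\|f^{g'}h\|\,d(f^{gh},f^{g'h})\lesssim\alpha_2(h)^2r.
\]
Put $j=\lceil b(h)\rceil$ and $r_j=e^jr\lesssim e^{-9m}$. Since $\alpha_1\alpha_2^2=e^b$ and $\alpha_3\alpha_2^2=e^{-a}$, we obtain
\begin{equation}\label{eq:rect}
 \|w\|\lesssim r_j\quad\text{and}\quad|\phi_hw|\le\|\phi_hh\|\|h^{-1}w\|\lesssim r_je^{-m}.
\end{equation}

For each of the $O(m)$ values of $j$, fix a cover of the space of lines by balls of radius $r_j$ with $r_j$-separated centers. Assign to $\gamma=gh$ a ball $B$ of the cover for $j=\lceil b(h)\rceil$ which contains $f^g$. Let $f_B$ be its center, and let $I_B$ be the set of all $h$ which occur in splittings assigned to $B$. By Lemma \ref{lem:slice}(2), $I_B\subset\cS^{4C}(f_B)$. For $h\in I_B$ we therefore have $\|f_B\wedge\phi_h\|\gtrsim1$, and the unit vector $e_h$ in the direction of $f_B\wedge\phi_h$ belongs to $E_{O(1)}(h)$.

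Parametrize the lines near $f_B$ as $f_B+Ar_jp$, where $p$ ranges over the unit disc of the plane $f_B^\perp$. If the constant $A$ is large, then the first bound in \eqref{eq:rect} shows that $f^g$ and $f^{g'}$ have parameters $p$ and $q$ in this disc. Up to sign,
\[
 \phi_hw=Ar_j\langle f_B\wedge\phi_h,q-p\rangle+O(r_j^2).
\]
The second bound in \eqref{eq:rect} thus gives
\begin{equation}\label{eq:strip}
 |\langle q-p,e_h\rangle|\le\delta,\quad\text{where }\delta=A'e^{-m}
\end{equation}
for a constant $A'\ge1$.

\emph{Step 2: discarding heavy strips.} Let $\lambda_B$ be the measure $r_j^{-t}\lambda$, restricted to this chart and written in the parameter $p$. By \eqref{eq:frost} and \eqref{eq:local}, the measure $\lambda_B$ and the vectors $(e_h)_{h\in I_B}$ satisfy the assumptions of Lemma \ref{lem:proj} for large $n$. Discard $\gamma=gh$ if the parameter of $f^g$ and the index $h$ form a heavy pair. For fixed $j$, the charts have bounded overlap. Hence the number of elements discarded is
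\[
 \lesssim m\,e^{\sigma(n-m)}\delta^{\eps-\sigma}|\lambda|\le e^{\sigma n-\eps m+o(n)},
\]
which is admissible.

\emph{Step 3: counting collisions.} Fix a ball $B(f',r)$ and consider the surviving elements $\gamma=gh$ with $f^\gamma\in B(f',r)$. By \eqref{eq:split}, $h^{-1}\in\cS^C(f^\gamma)$, so Lemma \ref{lem:slice}(2) gives $h^{-1}\in\cS^{4C}(f')$. Since $\ell(h^{-1})=\ell(h)$, at most $e^{\sigma m+o(m)}$ elements $h$ occur.

Fix such an $h$ and one surviving $gh$. By \eqref{eq:strip}, for all other survivors $g'h$ the line $f^{g'}$ lies in the strip through $f^g$, and this strip is not heavy. So there are at most $e^{\sigma(n-m)}r_j^t\delta^u$ of them. As $j\le\theta m+o(m)$, the total count is at most
\[
 e^{\sigma n+o(n)}r^te^{(\theta t-u)m}=e^{\sigma n+o(n)}r^{t'},
\]
as claimed.
\end{proof}

Each application of Lemma \ref{lem:increment} multiplies $t$ by the same number, which exceeds one. Consequently,
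\begin{equation}\label{eq:high}
 \text{if $\Gamma$ is bunched and $\omega<\sigma$, then $P(t)$ holds for some $t>2-\sigma$.}
\end{equation}

\begin{proposition}\label{prop:light}
Suppose that $\Gamma$ is bunched and $\omega<\sigma$. There is $0<\eta<1$ such that for every $c>0$ there is $c'>0$ with the following property. If $n$ is large, $m=\eta n$, and $\FF\subset\{h:|\ell(h)-m|\le D'\}$ satisfies
\[
 \sum_{h\in\FF}e^{-a(h)}\le e^{(\sigma-c)m},
\]
then, for every line $f$, there are at most $e^{(\sigma-c')n}$ pairs $(g,h)$ with $g\in\cS_{n-m}(f)$ and $h\in\FF\cap\cS(f^g)$.
\end{proposition}

\begin{proof}
Take $t$ from \eqref{eq:high}, and let $\eta$ be one third of the constant in $P(t)$. Choose $G\subset\cS_{n-m}(f)$ whose associated measure satisfies $\lambda^*(r)\le e^{cm/2}r^t$ for $r\ge e^{-m}$. The pairs with $g\notin G$ are few enough. At the cost of a factor $O(m)$, we may also assume that $e^{-a(h)}\asymp\delta$ on $\FF$ for a single $\delta$ with $e^{-m}\le\delta\le e^{-c_0m}$, where $c_0>0$ depends only on $\Gamma$.

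Let $\nu$ give mass $\delta e^{-\sigma m}$ to each $u_h$, $h\in\FF$, so that $|\nu|\lesssim e^{-cm}$. Consider a ball $B\subset\PP$ of radius $r\ge\delta$. If $u_h\in B$, then Lemma \ref{lem:slice}(1) gives $h\in\cS^{C'}(f')$ for a set of lines $f'$ of area $\gtrsim\delta$, each passing within $O(r)$ of the center of $B$. The set of all lines passing that close has area $O(r)$. By \eqref{eq:local}, each of them serves at most $e^{o(m)}(re^m)^\sigma$ elements $h$. Therefore
\[
 \nu^*(r)\le e^{o(m)}r^{1+\sigma}\quad\text{for }r\ge\delta.
\]

If $h\in\FF\cap\cS(f')$, then $|f'u_h|\le A\delta$ for a constant $A\ge1$. The number of pairs with $g\in G$ is thus
\[
 \lesssim e^{\sigma n}\iint\Phi_{A\delta}(f'v)\dd\nu(v)\dd\lambda(f').
\]
Write $\Phi_{A\delta}$ as a bounded function plus $O(m)$ terms $\Psi_r$ with $A\delta\le r\le1/100$. The bounded function contributes $O(|\nu||\lambda|)$ to the integral. By Lemma \ref{lem:L2}, each $\Psi_r$ contributes at most
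\[
 e^{o(n)}\bigl(r^{t+\sigma-2}e^{-cm}e^{cm/2}\bigr)^{1/2}\le e^{-cm/4+o(n)}.
\]
The claim follows.
\end{proof}

For $r\ge0$ and $\tau>0$, define the \emph{transversal tube}
\[
 T(f,r,\tau)=\{x\in\Lambda:|fx|\le r\text{ and }d(f,\phi_x)\ge\tau\}.
\]

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
We know that $\sigma\ge\max\{s-1,\omega\}$. If the inequality were strict, then by \eqref{eq:shadow} Proposition \ref{prop:light} would apply to the family of all $h$ with $|\ell(h)-m|\le D'$. It would give $\#\cS_n(f)\le e^{(\sigma-c')n}$ for all $f$ and all large $n$, contrary to the definition of $\sigma$.

Fix $\tau,\eps>0$. By Lemma \ref{lem:slice}(1), each $x\in T(f,e^{-n},\tau)$ lies in $E_K(\gamma)$ for some $\gamma\in\cS^{C'}_n(f)$. By \eqref{eq:shape} and Lemma \ref{lem:slice}(2), each such ellipse meets the tube in a set of diameter $O(e^{-n})$. So by \eqref{eq:local}, the part of the tube in a ball of radius $e^{-j}\ge e^{-n}$ is covered by $O(e^{(\sigma+\eps)(n-j)})$ balls of radius $e^{-n}$.

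Taking $j=0$ gives $\dimh(T(f,0,\tau))\le\sigma$. As $\tau\downarrow0$, these sets exhaust the limit points on $f$ with at most one exception, which proves the bound for lines.

Finally, let $Z$ be an $e^{-n}$-separated subset of $\Lambda$ in a ball of radius $e^{-j}\ge e^{-n}$. Each $z\in Z$ belongs to $T(f,e^{-n},\frac12)$ for a set of lines $f$ of area $\gtrsim e^{-n}$, and the union of these sets has area $O(e^{-j})$. Thus $\#Z\lesssim e^{(1+\sigma+\eps)(n-j)}$, and $\dima(\Lambda)\le1+\sigma$.
\end{proof}

\section{Hausdorff measure of limit sets having small slices}\label{sec:positive}

We turn to Theorem \ref{thm:positive}. Throughout the section, $\Gamma$ is bunched and $\omega<s-1$, so that $\sigma=s-1$. Lemma \ref{lem:tube} reduces the theorem to a linear bound for the measure of transversal tubes. The equality $\sigma=s-1$ gives this bound with a small loss, and Proposition \ref{prop:cauchy} removes the loss.

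Suppose that $\gamma\in\cS(f)$ and $x=\gamma y\in\Lambda\cap E_R(\gamma)$. By \eqref{eq:basic} and \eqref{eq:dual},
\begin{equation}\label{eq:pull}
 |f^\gamma y|=\frac{\|\gamma y\|}{\|f\gamma\|}|fx|\asymp e^{a(\gamma)}|fx|,\qquad
 d(f^\gamma,\phi_y)=\frac{\|\gamma^{-1}(f\wedge\phi_x)\|}{\|f\gamma\|\|\phi_x\gamma\|}\gtrsim d(f,\phi_x).
\end{equation}

\begin{lemma}\label{lem:tube}
Let $\eps\ge0$. If for every $\tau>0$ we have $\mu(T(f,r,\tau))\lesssim r^{1-\eps}$ for all $f$ and $0<r\le1$, then $\mu^*(r)\lesssim r^{s-\eps}$ for $0<r\le1$.
\end{lemma}

\begin{proof}
Let $x\in\Lambda$ and let $r=e^{-n}$ be small. Choose $\gamma\in\Gamma_n$ on a ray to $x$, and a line $f$ through $x$ with $d(f,\phi_x)=1$. Then $\gamma\in\cS^{C'}(f)$ and $B(x,r)\subset E_{O(1)}(\gamma)$. By uniform continuity, $d(f,\phi_z)\ge\frac12$ for $z\in\Lambda\cap B(x,r)$. By \eqref{eq:pull}, $\gamma^{-1}$ maps this set into $T(f^\gamma,O(e^{-b(\gamma)}),\tau)$ for a fixed $\tau>0$. Now \eqref{eq:scale} gives
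\[
 \mu(B(x,r))\lesssim e^{-\psi(\gamma)-(1-\eps)b(\gamma)}\le e^{-(s-\eps)\ell(\gamma)}.\qedhere
\]
\end{proof}

By Lemma \ref{lem:slice}(1), $T(f,r,\tau)$ is covered by ellipses $E_K(\gamma)$ with $\gamma\in\cS^{C'}(f)$ and $e^{-a(\gamma)}\asymp r$. These have measure $\lesssim re^{-\sigma\ell(\gamma)}$, and $\ell(\gamma)\lesssim\log(1/r)$ for small $r$. Summing over them and using Lemma \ref{lem:tube}, we obtain for every $\tau>0$
\begin{equation}\label{eq:weak}
 \mu(T(f,r,\tau))\le r^{1-o(1)}\quad\text{and}\quad\mu^*(r)\le r^{s-o(1)}\quad\text{as }r\downarrow0.
\end{equation}

Fix a Lipschitz function $\zeta\colon[0,\infty)\to[0,1]$ which vanishes on $[0,\frac12]$ and equals one on $[1,\infty)$.

\begin{proposition}\label{prop:cauchy}
For every $\tau>0$ there is $c>0$ such that, for all lines $f$ and all small $\delta$,
\[
 \biggl|\int\Psi_\delta(fx)\chi(x)\dd\mu(x)\biggr|\le\delta^c,\quad\text{where }\chi(x)=\zeta(d(f,\phi_x)/\tau).
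\]
\end{proposition}

\begin{proof}
We choose $C$ in terms of $\tau$ in Step 1. By \eqref{eq:high}, $P(t)$ holds for this $C$ and some $t>3-s$. Let $\eta$ be half of the constant in $P(t)$, and write $\delta=e^{-k}r$ with $r=e^{-\eta k}$.

\emph{Step 1: magnification.} Let $\mathcal A=\{\gamma:k\le a(\gamma)<k+D\}$ and, for $\gamma\in\mathcal A$ and $x\in\Lambda$, put
\[
 \tilde\chi_\gamma(x)=\zeta\biggl(\frac{K}{\alpha_1(\gamma)\|\gamma^{-1}x\|}\biggr),\qquad\chi_\gamma=\frac{\tilde\chi_\gamma}{\sum_{\gamma'\in\mathcal A}\tilde\chi_{\gamma'}}.
\]
The function $\tilde\chi_\gamma$ equals one on $E_K(\gamma)$ and vanishes outside $E_{2K}(\gamma)$. So the denominator is at least one, and the $\chi_\gamma$ form a partition of unity on $\Lambda$. If $\Psi_\delta(fx)\chi(x)\chi_\gamma(x)\ne0$ for some $x$, then \eqref{eq:dual} and Lemma \ref{lem:slice}(1) give $\gamma\in\cS^C(f)$, where $C\ge C_0$ depends only on $\tau$.

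For such $\gamma$, put $X(y)=\|\gamma y\|/\alpha_1(\gamma)$ and $Y(y)=\alpha_3(\gamma)\|\phi_y\gamma^{-1}\|$. Substituting $x=\gamma y$ and using \eqref{eq:ps} and \eqref{eq:pull}, we write the integral in the statement as
\[
 \sum_{\gamma\in\mathcal A\cap\cS(f)}e^{-\sigma\ell(\gamma)}J_\gamma,\qquad J_\gamma=\int H_\gamma(y)\Psi_{w_\gamma(y)}(f^\gamma y)\dd\mu(y),
\]
where
\[
 H_\gamma(y)=\frac{\alpha_2(\gamma)}{\|f\gamma\|}X(y)^{-s}Y(y)^{2-s}\chi(\gamma y)\chi_\gamma(\gamma y),\qquad
 w_\gamma(y)=\delta e^{a(\gamma)}\frac{\alpha_2(\gamma)}{\|f\gamma\|}X(y).
\]

Equip $\Lambda$ with the metric $d(y,y')+d(\phi_y,\phi_{y'})$, inherited from the three-dimensional flag manifold. The functions $X$ and $Y$ are uniformly Lipschitz and at most one. By \eqref{eq:dual}, they are bounded from below on the support of $\chi_\gamma\circ\gamma$, so $\gamma$ is uniformly Lipschitz near this support. By Lemma \ref{lem:overlap}, only those $\gamma'$ for which $(\gamma')^{-1}\gamma$ lies in a fixed finite set matter in the definition of $\chi_\gamma$. For them,
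\[
 \tilde\chi_{\gamma'}(\gamma y)=\zeta\biggl(\frac{K\alpha_1(\gamma)X(y)}{\alpha_1(\gamma')\|(\gamma')^{-1}\gamma y\|}\biggr)
\]
is uniformly Lipschitz. We conclude that $H_\gamma$ and $w_\gamma/r$ are uniformly bounded and uniformly Lipschitz. On the support of $H_\gamma$, we have $w_\gamma\asymp r$ and, by \eqref{eq:pull}, $d(f^\gamma,\phi_y)\gtrsim1$. In particular, \eqref{eq:weak} gives $|J_\gamma|\le e^{o(k)}$.

\emph{Step 2: freezing the weights.} Put $\xi=r^{(s+t-3)/10}$. Partition $\Lambda$ into $O(\xi^{-3})$ Borel sets $Q$ of diameter at most $\xi$. Let $W$ be an $r\xi$-dense set of $O(\xi^{-1})$ numbers in the range $w\asymp r$ found above. On each $Q$ which meets the support of $H_\gamma$, replace $H_\gamma$ by one of its values and $w_\gamma$ by a nearby element of $W$. The integrand changes by $O(\xi/r)$, and it changes only inside a tube $T(f^\gamma,O(r),\tau')$ with $\tau'>0$ fixed. By \eqref{eq:weak},
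\begin{equation}\label{eq:freeze}
 |J_\gamma|\lesssim\xi e^{o(k)}+\sum_Q\sum_{w\in W}\biggl|\int_Q\Psi_w(f^\gamma y)\dd\mu(y)\biggr|.
\end{equation}
The double sum depends on $\gamma$ only through the line $f^\gamma$.

\emph{Step 3: summation.} Each $\gamma\in\mathcal A\cap\cS(f)$ belongs to $\cS_n(f)$ for an integer $n$ with $k-1\le n\lesssim k$. Given $\eps>0$, apply $P(t)$ at all these levels. The discarded elements have total weight $\sum e^{-\sigma\ell(\gamma)}\le e^{-c_1k}$ for some $c_1=c_1(\eps)>0$, so they contribute at most $e^{-c_1k+o(k)}$.

The sum $\lambda$ of the associated measures satisfies $|\lambda|\le e^{o(k)}$ and $\lambda^*(w)\le e^{O(\eps k)}r^t$ for $w\in W$. Apply Lemma \ref{lem:L2} to $\mu|_Q$ and $\lambda$, and use \eqref{eq:weak} and \eqref{eq:freeze}. The remaining elements contribute at most
\[
 \xi e^{o(k)}+\xi^{-4}r^{(s+t-3)/2}e^{O(\eps k)+o(k)}\lesssim\xi e^{O(\eps k)+o(k)}.
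\]
As $\xi$ is a fixed positive power of $\delta$, choosing $\eps$ small finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Fix $\tau>0$. Since $\Psi_\delta=\Phi_\delta-\Phi_{2\delta}$, summing Proposition \ref{prop:cauchy} over dyadic scales shows that $\int\Phi_\delta(fx)\chi(x)\dd\mu(x)$ is bounded uniformly in $f$ and $\delta$. This integral is at least $\delta^{-1}\mu(T(f,\delta,\tau))$. Lemma \ref{lem:tube} with $\eps=0$ gives $\mu^*(r)\lesssim r^s$, and Theorem \ref{thm:char} applies.
\end{proof}

\section{Overlap exponent of algebraic and typical representations}\label{sec:typical}

We finish by proving Theorems \ref{thm:alg} and \ref{thm:typical}. The first rests on Liouville's inequality, a familiar way to turn approximate coincidences into exact ones. The second splits into an openness statement, Proposition \ref{prop:open}, and a density statement, Proposition \ref{prop:dense}. By Lemma \ref{lem:anosov}(1), each non-trivial element of $\Gamma$ has three real eigenvalues of distinct moduli.

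\begin{proof}[Proof of Theorem \ref{thm:alg}]
By Lemma \ref{lem:count}, it suffices to show that $\omega\le\beta_*$. Let $n$ be large, and let $E$ be a set of at least two elements $\gamma$ with $\ell(\gamma)\le n$ and $d(f^\gamma,f')\le e^{-Mn}$. Below, the constants in $O(n)$ do not depend on $M$. Each $g\in EE^{-1}$ has word length $O(n)$ and satisfies $d(f^g,f)\le e^{-Mn+O(n)}$.

Pick a non-trivial $g_0\in EE^{-1}$, with eigenvalues $z_i$ and spectral projections $\Pi_i$. The $z_i$, the entries of the $\Pi_i$, and the entries of each $g\in EE^{-1}$ are algebraic numbers of bounded degree and logarithmic height $O(n)$. By Liouville's inequality, the modulus of such a number is either zero or between $e^{-O(n)}$ and $e^{O(n)}$.

For some $z\in\R$ we have $\|fg_0-zf\|\le e^{-Mn+O(n)}$. Hence $|z_i-z|\|f\Pi_i\|\le e^{-Mn+O(n)}$ for all $i$, while $|z_i-z|\ge e^{-O(n)}$ for at least two indices. So $f$ is within $e^{-Mn+O(n)}$ of the line given by a non-zero row $f_0$ of one of the $\Pi_i$. For $g\in EE^{-1}$, the entries of $f_0g\wedge f_0$ have bounded degree, height $O(n)$, and modulus at most $e^{-Mn+O(n)}$. If $M$ is large, they vanish. Thus $EE^{-1}$ lies in the stabilizer $H$ of a line.

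Hyperbolic groups have the rapid decay property \cite{dlH}: there is a polynomial $p$ such that $\|F*F'\|_2\le p(k)\|F\|_2\|F'\|_2$ whenever $F$ is supported on elements of length at most $k$. Therefore $F_q=(1_E*1_{E^{-1}})^{*q}$ satisfies $\|F_q\|_1=(\#E)^{2q}$ and $\|F_q\|_2\le(n^{O(1)}\#E)^q$. By the Cauchy--Schwarz inequality, its support has at least $(n^{-O(1)}\#E)^{2q}$ elements. These lie in $H$ and have $\ell\le2qn$, as $\ell$ is subadditive and symmetric. Letting $q\to\infty$ gives $\#E\le n^{O(1)}e^{\beta(H)n}\le n^{O(1)}e^{\beta_*n}$.
\end{proof}

For openness we use the strict convexity of critical exponents \cite{PS,CZZ}. If $\Gamma$ is Zariski dense and Anosov, and two distinct positive linear combinations of $a$ and $b$ have critical exponent one, then their mean has critical exponent less than one. By inversion, both $a+(s-1)\ell$ and $b+(s-1)\ell$ have critical exponent one. Hence, for Zariski dense $\Gamma$,
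\begin{equation}\label{eq:convex}
 \beta(\Gamma)<s-\tfrac12.
\end{equation}

\begin{proposition}\label{prop:open}
If $\rho$ is a Zariski dense bunched Anosov representation with $\omega<s-1$, then $\omega<s-1$ on a neighborhood of $\rho$.
\end{proposition}

\begin{proof}
Choose $K$, and hence $C_0$, uniformly near $\rho$. We first work with $\rho$ and $C=8C_0$; recall that $\sigma=s-1$. By \eqref{eq:convex}, there is $\eps>0$ with $\beta(\Gamma)-\frac12+2\eps<\sigma$. For large $m$, the family
\[
 \FF_m=\{h:|\ell(h)-m|\le D'\text{ and }a(h)\ge(\tfrac12-\eps)m\}
\]
then satisfies $\sum_{h\in\FF_m}e^{-a(h)}\le e^{(\sigma-\eps)m}$.

Take $\eta$ from Proposition \ref{prop:light} and $I$ with $(1-\eta)^I<\eps/2$. Cut an admissible segment to $\gamma\in\cS_n(f)$ at the levels $n_i=(1-\eta)^in$ for $1\le i\le I$. For $0\le i<I$, the block between levels $n_{i+1}$ and $n_i$ belongs to $\FF_{\eta n_i}$ for at most $e^{(\sigma-c')n_i}e^{\sigma(n-n_i)+o(n)}$ elements $\gamma$. So, for some $0<c<1$, all but $e^{(\sigma-c)n}$ elements of $\cS_n(f)$ satisfy
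\[
 a(\gamma)\le(\tfrac12-\eps)n+n_I+O(I),\quad\text{and hence}\quad a(\gamma)-b(\gamma)\le-\eps n.
\]
It follows that $\sum_{\gamma\in\cS_n(f)}e^{-\sigma\ell(\gamma)+c(a(\gamma)-b(\gamma))/2}$ decays exponentially, uniformly in $f$. We can thus fix $0<\sigma'<s(\rho)-1$ such that
\[
 Z_k(\rho,C)=\sup_f\sum_{\gamma\in\cS^C(f),\ |\gamma|=k}e^{-\sigma'\ell(\gamma)+c(a(\gamma)-b(\gamma))/2}
\]
tends to zero as $k\to\infty$ for $C=8C_0$.

Cutting admissible segments gives $Z_{k+k'}\le K^6Z_kZ_{k'}$ for every $C$ and every representation near $\rho$. Fix $k$ with $Z_k(\rho,8C_0)\le K^{-6}/4$, and let $\rho'$ be close to $\rho$. By compactness of the space of lines, segments of length $k$ from the identity which are $4C_0$-admissible for $\rho'$ are $8C_0$-admissible for $\rho$. Hence $Z_k(\rho',4C_0)\le K^{-6}/2$, and $\sum_jZ_j(\rho',4C_0)<\infty$. Therefore, for $\rho'$,
\begin{equation}\label{eq:half}
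 \#\{\gamma\in\cS^{4C_0}(f):\ell(\gamma)\le n\text{ and }a(\gamma)\ge b(\gamma)\}\lesssim e^{\sigma'n}.
\end{equation}

Now let $\gamma\in\cS^{C_0}(f)$ be long, with $\ell(\gamma)\le n$ and $d(f^\gamma,f')\le e^{-2n}$. By Lemma \ref{lem:slice}(2), $\gamma^{-1}\in\cS^{4C_0}(f')$. One of $\gamma$ and $\gamma^{-1}$ has $a\ge b$, so \eqref{eq:half}, applied to $f$ and $f'$, gives $\omega(\rho')\le\sigma'$. By continuity of $s$, we have $\sigma'<s(\rho')-1$ near $\rho$.
\end{proof}

\begin{proposition}\label{prop:dense}
In the setting of Theorem \ref{thm:typical}, the Zariski dense representations with algebraic entries and $\beta_*=0$ are dense in $\mathcal B$.
\end{proposition}

\begin{proof}
The $\Q$-variety $V=\Hom(\Gamma_0,\SL_3)$ is absolutely irreducible. This is clear for free groups and is proved in \cite{RBC} for surface groups. Irreducible real representations in dimension three are absolutely irreducible, and hence are smooth points of $V$; see \cite{Goldman}.

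Let $U_1\subset\mathcal B$ be open and non-empty. The image of a representation in $\mathcal B$ is either Zariski dense or contained in a conjugate of $\mathrm{SO}(2,1)$. In the second case every element has the eigenvalue one, which is a proper algebraic condition on $V$. After shrinking $U_1$, we may assume that all its elements are Zariski dense.

Let $\rho_2$ be the symmetric square of a convex cocompact representation of $\Gamma_0$ in $\SL_2(\R)$. Its limit set lies on a conic, so no three limit points are collinear. The group $\Gamma_0$ acts cocompactly on distinct triples of boundary points. By Lemma \ref{lem:anosov}(4), the same property therefore holds on a neighborhood $U_2$ of $\rho_2$.

For representations in $U_2$, line stabilizers are cyclic. Indeed, the proof of Lemma \ref{lem:count} shows that the stabilizer $H$ of $f$ is cyclic or, up to finitely many elements, contained in $\cS^{C'}(f)$. In the latter case, \eqref{eq:basic} shows that all limit points of $H$ lie on $f$. There are then at most two of them, and $H$ is cyclic.

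Pick distinct smooth points $\rho_i'\in U_i$ and let $N=\dim V$. By interpolation, there is a real polynomial map $\pi\colon V\to\mathbb A^N$ with $\pi(\rho_1')=\pi(\rho_2')$ whose differential is invertible at both points. After a small perturbation, $\pi$ has rational coefficients and $\pi(U_1)\cap\pi(U_2)$ still has non-empty interior in $\R^N$. By Hilbert's irreducibility theorem \cite[Chapter 9]{Lang}, the rational points whose fiber is a single finite Galois orbit are dense in $\R^N$. Hence some $\rho\in U_1$ has algebraic entries and a Galois conjugate $\rho^*\in U_2$.

Suppose that $\rho(H)$ fixes a line, where $H$ is non-trivial. This line is an eigenline of a non-trivial element, so it is defined over the algebraic numbers. Its conjugate is fixed by $\rho^*(H)$, and it is real because non-trivial elements of $\rho^*(\Gamma_0)$ have distinct real eigenvalues. Thus $H$ is cyclic, and $\beta_*(\rho)=0$.
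\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
The set $\mathcal B$ is open because irreducibility and the Anosov property are open conditions and $s+\kappa$ is continuous. By Theorem \ref{thm:alg}, the representations of Proposition \ref{prop:dense} have $\omega=0<s-1$. By Proposition \ref{prop:open}, each of them has a neighborhood on which $\omega<s-1$.
\end{proof}

\end{document}
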